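\documentclass[12pt]{amsart}

\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\vol}{vol}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}

\title[Stability of the Khovanskii--Teissier Inequality]
{Stability of the Khovanskii--Teissier Inequality:
The Sharp Exponent and a Dimensional Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

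\begin{document}

\begin{abstract}
We prove the sharp quantitative forms of the Khovanskii--Teissier and
Brunn--Minkowski inequalities for big classes on a compact K\"ahler manifold of
dimension $n$. If two classes of volume one have Khovanskii--Teissier deficit
$\delta$, then both dominate a single class of volume at least
$1-\frac92n^{3/2}\sqrt\delta$. The power of $\delta$ is optimal. This extends the
theorem of Figalli--Maggi--Pratelli from convex bodies to K\"ahler geometry. For
convex bodies it lowers the order of their constant to $n^3$, compared with the
order $n^5\log n$ given by the work of Kolesnikov--Milman and Klartag. The main
tool is an auxiliary equation of $J$-type built from a test form, as in the work
of Fu--Zhang on destabilizing divisors.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a connected compact K\"ahler manifold of dimension $n\geq2$, and
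$\omega$ is a K\"ahler form on it. The Khovanskii--Teissier inequality states that
nef classes $\alpha,\beta\in H^{1,1}(M,\R)$ satisfy
\begin{equation}\label{eq:KT}
\alpha^{n-1}\cdot\beta\geq(\alpha^n)^{\frac{n-1}{n}}(\beta^n)^{\frac1n}.
\end{equation}
On a toric manifold it becomes the anisotropic isoperimetric inequality for convex
polytopes.

Teissier~\cite{Tei} asked when equality holds in~\eqref{eq:KT}. He also asked for
refinements of Bonnesen type, in which the deficit controls how far the two
classes are from being proportional. For nef and big classes, equality forces
proportionality. This was proved by Boucksom--Favre--Jonsson~\cite{BFJ} for divisor
classes and by Fu--Xiao~\cite{FX} on K\"ahler manifolds. Hu--Xiao~\cite{HX}
approached proportionality and its stability through the Hodge index theorem, and
Hu~\cite{Hu} recently determined the equality cases of the supercritical mixed
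inequalities on projective manifolds.

In convex geometry the sharp refinement is known. For convex bodies
$K,L\subset\R^n$ with nonempty interiors, let $r=(|K|/|L|)^{1/n}$ and
\[
A(K,L):=\min_{x\in\R^n}\frac{|K\triangle(x+rL)|}{|K|},\qquad
\delta(K,L):=\frac{V(K,\dots,K,L)}{|K|^{\frac{n-1}{n}}|L|^{\frac1n}}-1,
\]
where $V$ is the mixed volume.

\begin{theorem}[Figalli--Maggi--Pratelli~\cite{FMP1,FMP2}]\label{thm:FMP}
There is a constant $C_n$, growing polynomially with $n$, such that
$A(K,L)^2\leq C_n\,\delta(K,L)$ for all such $K$ and $L$.
\end{theorem}

Both quantities make sense for cohomology classes. Write $\gamma\leq\alpha$ if
$\alpha-\gamma$ is pseudoeffective. For big classes $\alpha$ and $\beta$, let
$\widehat\alpha:=\vol(\alpha)^{-1/n}\alpha$ and
\[
m(\alpha,\beta):=\max\{\vol(\gamma)\,:\,\gamma\leq\alpha,\ \gamma\leq\beta\}.
\]
The \emph{asymmetry} and the \emph{deficit} of the pair are
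\begin{equation}\label{eq:def}
A(\alpha,\beta):=2\bigl(1-m(\widehat\alpha,\widehat\beta)\bigr),\qquad
\delta(\alpha,\beta):=\langle\widehat\alpha^{\,n-1}\cdot\widehat\beta\rangle-1 .
\end{equation}
The brackets denote the positive product, which is the usual intersection number
when the classes are nef. These definitions are direct translations of the convex
ones, and they reduce to them on toric manifolds.

The problem considered here is whether Theorem~\ref{thm:FMP} holds on every compact
K\"ahler manifold. The strongest earlier estimate that we know of is the Diskant
inequality of~\cite{BFJ}. It rests on the differentiability of the volume, and so
it extends to transcendental classes by the work of Witt Nystr\"om~\cite{WN} and
Tosatti~\cite{Tos}. For nef classes of volume one, it shows that the largest $s$
with $s\beta\leq\alpha$ satisfies
\[
1-s\leq\bigl((1+\delta)^{\frac n{n-1}}-1\bigr)^{1/n}.
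\]
This gives $A^n\leq C(n)\,\delta$, which has the right exponent only on surfaces.
One cannot do better by estimating $s$: if $\beta$ is the pullback of a K\"ahler
class to the blow-up of a point and $\alpha=\beta-t\{E\}$, then after
normalization $1-s$ has order $t$ and $\delta$ has order $t^n$. The proof
in~\cite{FMP1,FMP2} does not carry over either, since it applies a
trace--Poincar\'e inequality to a transport map between the two bodies.

Our first result solves the problem, with a constant that does not depend on $M$.

\begin{theorem}\label{thm:main}
Let $\alpha$ and $\beta$ be big classes on a compact K\"ahler manifold $M$ of
dimension $n\geq2$. Then
\begin{equation}\label{eq:main}
A(\alpha,\beta)^2\leq81\,n^3\,\delta(\alpha,\beta).
\end{equation}
\end{theorem}

The exponent $2$ is optimal on every $M$ with $h^{1,1}(M)\geq2$; see
Remark~\ref{rem:sharp}. Geometrically, Theorem~\ref{thm:main} is an existence
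statement. When the deficit is small, one can subtract a closed positive current
from each of $\widehat\alpha$ and $\widehat\beta$ and reach the same class, while
losing only $O(\sqrt\delta)$ of the volume. The theorem is deduced from the
following estimate.

\begin{proposition}\label{prop:key}
Let $\alpha$ and $\beta$ be K\"ahler classes on $M$ with $\alpha^n=\beta^n=1$.
Suppose that $\Gamma\in H^{n-1,n-1}(M,\R)$ satisfies
\begin{equation}\label{eq:sandwich}
0\leq\Gamma\cdot\xi\leq\alpha^{n-1}\cdot\xi
\qquad\text{for every pseudoeffective class }\xi.
\end{equation}
Then
\begin{equation}\label{eq:key}
\Gamma\cdot(\alpha-\beta)\leq\sqrt{2n\,\delta(\alpha,\beta)}.
\end{equation}
\end{proposition}

The method comes from the work of Fu--Zhang~\cite[Section~3]{FZ} on the semistable
$J$-equation, which builds on the mass concentration arguments of
Demailly--P\u aun~\cite{DP} and Chen~\cite{Chen}. To estimate an intersection number
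against an arbitrary test class, they insert the test form into the right-hand
side of an auxiliary $J$-equation. The resulting constant is purely numerical, so
the estimate survives modifications and can be played against prime divisors. Our
test form is a Gauduchon form $G$ determined by $\Gamma$, and the corresponding
equation is
\begin{equation}\label{eq:ideal}
\chi_u^n=\chi_u\wedge G,\qquad\chi_u:=\chi+\ddb u>0,\qquad\chi\in\alpha .
\end{equation}
For $n=2$ this is the $J$-equation. It turns the test measure into the volume form,
and this takes the place of the trace--Poincar\'e inequality. Equations of this
kind with closed coefficient forms were studied by Fang--Ma~\cite{FM}. Our $G$ need
not be closed, and we solve~\eqref{eq:ideal} only up to a small error in $L^1$.

We also borrow two older devices. Testing against Gauduchon forms with the help of
a Monge--Amp\`ere equation is due to Chiose~\cite{Chi}; see also
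Popovici~\cite{Pop}. Comparing two metrics with the same volume form through the
arithmetic--geometric mean inequality is the method of~\cite{FX}, and its real
analogue underlies~\cite{FMP1,FMP2}.

We show next that $A$ satisfies the triangle inequality. This leads to the sharp
stability of the Brunn--Minkowski inequality.

\begin{theorem}\label{thm:BM}
Let $\alpha$ and $\beta$ be big classes on a compact K\"ahler manifold $M$ of
dimension $n\geq2$, and put $a=\vol(\alpha)^{1/n}$ and $b=\vol(\beta)^{1/n}$. Then
\[
\vol(\alpha+\beta)^{1/n}\geq a+b+\frac{ab}{a+b}\cdot\frac{A(\alpha,\beta)^2}{81\,n^3}.
\]
\end{theorem}

On toric manifolds the two theorems give new information about convex bodies.

\begin{corollary}\label{cor:convex}
Theorem~\ref{thm:FMP} holds with $C_n=81n^3$. Moreover, with $a=|K|^{1/n}$ and
$b=|L|^{1/n}$,
\[
|K+L|^{1/n}\geq a+b+\frac{ab}{a+b}\cdot\frac{A(K,L)^2}{81\,n^3}.
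\]
\end{corollary}

Segal~\cite{Seg} obtained $C_n=O(n^7)$, and Harutyunyan~\cite{Har} obtained $O(n^6)$.
Kolesnikov--Milman~\cite{KM} bounded $C_n$ by $O(n^5)$ times the square of the
Kannan--Lov\'asz--Simonovits constant. This is $O(n^5\log n)$ by Klartag's
estimate~\cite{Kla}, and a dimension-free bound for that constant gives $O(n^5)$.
We know of no better earlier bound for general convex bodies. Harutyunyan
conjectured that the optimal order is $n^2$. We come within one factor of $n$ of
that conjecture, but we do not prove it.

Section~\ref{sec:prelim} collects the facts on positive cones and volumes that we
use. Section~\ref{sec:key} treats the auxiliary equation and proves
Proposition~\ref{prop:key}. Section~\ref{sec:stability} derives
Theorem~\ref{thm:main}, first for K\"ahler classes and then for big classes, and
ends with Theorem~\ref{thm:BM} and Corollary~\ref{cor:convex}.

\section{Preliminaries}\label{sec:prelim}

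Let $\E\subset H^{1,1}(M,\R)$ be the pseudoeffective cone, and let
$\E^*\subset H^{n-1,n-1}(M,\R)$ be its dual. If $\alpha$ is K\"ahler, then
$\alpha^{n-1}$ is positive on $\E\setminus\{0\}$, so it is an interior point of
$\E^*$. In particular, the sets $\{\gamma:0\leq\gamma\leq\beta\}$ are compact. In
every modification $\mu:\widetilde M\to M$ below, $\widetilde M$ is a compact K\"ahler
manifold.

\begin{definition}
A class is \emph{modified K\"ahler} if it equals $\mu_*\widetilde\zeta$ for a
modification $\mu$ and a K\"ahler class $\widetilde\zeta$ on $\widetilde M$. It is
\emph{modified nef} if it is a limit of modified K\"ahler classes.
\end{definition}

\begin{proposition}[Boucksom~\cite{Bou04}]\label{prop:Zariski}
The modified K\"ahler classes form an open convex cone. Every $\xi\in\E$ can be
written as $\xi=Z+\{N\}$, where $Z$ is modified nef and $N$ is an effective
$\R$-divisor.
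\end{proposition}

A \emph{Gauduchon form} is a smooth positive definite $(n-1,n-1)$-form $G$ with
$\partial\bar\partial G=0$. It equals $\eta^{n-1}$ for a unique Hermitian metric
$\eta$; see~\cite{Mic}. If $T$ is a closed real $(1,1)$-current, then
$\int_MT\wedge G$ depends only on the class of $T$, by the
$\partial\bar\partial$-lemma. We say that $G$ \emph{represents}
$\Gamma\in H^{n-1,n-1}(M,\R)$ if $\int_MT\wedge G=\Gamma\cdot\{T\}$ for all such $T$.

\begin{proposition}[Lamari~{\cite[Lemme~3.3]{Lam}}]\label{prop:Lamari}
A class $\xi$ lies in $\E$ if and only if $\int_M\xi\wedge G\geq0$ for every
Gauduchon form $G$. Consequently, every interior point of $\E^*$ is represented by
a Gauduchon form.
\end{proposition}

The second assertion holds because, by the first, the represented classes form a
convex cone whose closure is $\E^*$.

We write $\langle T_1\wedge\dots\wedge T_p\rangle$ for the non-pluripolar product of
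closed positive $(1,1)$-currents. It is multilinear, and it is a closed positive
current~\cite[Theorem~1.8]{BEGZ}.

\begin{theorem}[Darvas--Di Nezza--Lu~{\cite[Theorem~1.1]{DDL1}}]\label{thm:mass}
For $1\leq i\leq n$, let $T_i$ and $T_i'$ be cohomologous closed positive
$(1,1)$-currents on $M$, with $T_i'$ less singular than $T_i$. Then
$\int_M\langle T_1\wedge\dots\wedge T_n\rangle\leq
\int_M\langle T'_1\wedge\dots\wedge T'_n\rangle$.
\end{theorem}

The positive product $\langle\alpha_1\cdots\alpha_p\rangle$ of big classes is the
class of the non-pluripolar product of currents with minimal singularities. One
sets $\vol(\alpha)=\langle\alpha^n\rangle$ if $\alpha$ is big, and $\vol(\alpha)=0$
otherwise. The following properties are standard; see~\cite{Bou02,BEGZ,BDPP}.

\begin{enumerate}[label=(V\arabic*)]
\item\label{V1} The volume is continuous, homogeneous of degree $n$, increasing for
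$\leq$, and positive exactly on the big cone. On that cone, $\vol^{1/n}$ is
superadditive.
\item\label{V2} For a modification $\mu$, we have $\vol(\mu^*\alpha)=\vol(\alpha)$
and $\vol(\mu_*\widetilde\alpha)\geq\vol(\widetilde\alpha)$. Both $\mu^*$ and $\mu_*$
preserve $\leq$, and the kernel of $\mu_*$ is spanned by the exceptional prime
divisors.
\item\label{V3} The positive product is homogeneous, superadditive and increasing in
each variable, for the order given by closed positive currents. It is the cup
product on nef and big classes. For $p=n$ it is invariant under pullback by
modifications.
\item\label{V4} (Fujita approximation.) Given big classes $\alpha$ and $\beta$, there
are modifications $\mu$ and K\"ahler classes $\widetilde\alpha\leq\mu^*\alpha$ and
$\widetilde\beta\leq\mu^*\beta$ whose volumes are arbitrarily close to
$\vol(\alpha)$ and $\vol(\beta)$.
\end{enumerate}

By compactness and~\ref{V1}, the maximum defining $m(\alpha,\beta)$ is attained and
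is positive. Finally, we need the derivative of the volume.

\begin{theorem}\label{thm:derivative}
Let $\gamma$ be a big class on $M$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \textup{(Witt Nystr\"om~\cite{WN} for projective $M$, Tosatti~\cite{Tos} in
general.)} The volume is differentiable at $\gamma$, and
$\frac{d}{ds}\big|_{s=0}\vol(\gamma+s\xi)=n\langle\gamma^{n-1}\rangle\cdot\xi$.
\item \textup{(Vu~\cite[Theorem~1.1]{Vu}.)} For a prime divisor $D$,
\[
\frac{d}{ds}\Big|_{s=0}\vol(\gamma+s\{D\})
=n\lim_{\varepsilon\to0^+}\int_{D_{\mathrm{reg}}}
\bigl\langle(T_{\gamma+\varepsilon\omega}|_{D_{\mathrm{reg}}})^{n-1}\bigr\rangle .
\]
Here $T_{\gamma+\varepsilon\omega}$ is a current with minimal singularities in
$\gamma+\varepsilon\{\omega\}$, and the integral is zero if its potentials are
identically $-\infty$ on $D$.
\end{enumerate}
\end{theorem}

Differentiating the relations $\vol((1+s)\gamma)=(1+s)^n\vol(\gamma)$ and
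$\vol(\gamma+s\beta)^{1/n}\geq\vol(\gamma)^{1/n}+s\vol(\beta)^{1/n}$ at $s=0^+$, we
obtain, for big $\gamma$ and $\beta$,
\begin{equation}\label{eq:Euler}
\langle\gamma^{n-1}\rangle\cdot\gamma=\vol(\gamma),\qquad
\langle\gamma^{n-1}\rangle\cdot\beta\geq\vol(\gamma)^{\frac{n-1}n}\vol(\beta)^{\frac1n}.
\end{equation}

\section{The auxiliary equation and the key estimate}\label{sec:key}

This section proves Proposition~\ref{prop:key}. We approach~\eqref{eq:ideal} through
equations in which the test form appears with a power $\theta<1$. These are always
solvable. The cohomological condition on $G$ is used only when $\theta\to1$.

For a Hermitian metric $\eta$, a positive $(1,1)$-form $\Omega$ and $0<\theta<1$, put
\[
F_\theta(\Omega,\eta):=\log\frac{\Omega^n}{\eta^n}
-\theta\log\frac{\Omega\wedge\eta^{n-1}}{\eta^n}.
\]
If $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $\Omega$ with respect to $\eta$
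and $\sigma_1=\sum_i\lambda_i$, this equals
\[
f_\theta(\lambda)=\sum_i\log\lambda_i-\theta\log\frac{\sigma_1}{n}.
\]
We have $\partial_if_\theta=\lambda_i^{-1}-\theta\sigma_1^{-1}>0$. By the
Cauchy--Schwarz inequality and $\sum_i\lambda_i^2\leq\sigma_1^2$,
\[
D^2f_\theta(x,x)=-\sum_i\frac{x_i^2}{\lambda_i^2}
+\frac{\theta}{\sigma_1^2}\Bigl(\sum_ix_i\Bigr)^2\leq0 .
\]
Since $f_\theta$ is symmetric, $F_\theta(\cdot,\eta)$ is increasing and concave on
positive forms.

\begin{lemma}\label{lem:solve}
Let $\chi$ be a K\"ahler form, $\eta$ a Hermitian metric and $0<\theta<1$. There are
a constant $c_\theta>0$ and a K\"ahler form $\chi_\theta=\chi+\ddb u_\theta$, with
$\sup_Mu_\theta=0$, such that
\begin{equation}\label{eq:aux}
\chi_\theta^n=c_\theta
\Bigl(\frac{\chi_\theta\wedge\eta^{n-1}}{\eta^n}\Bigr)^{\theta}\eta^n .
\end{equation}
\end{lemma}

\begin{proof}
Let $h=F_\theta(\chi,\eta)$. For $0\leq s\leq1$, consider the equation
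\begin{equation}\label{eq:path}
F_\theta(\chi+\ddb u,\eta)=(1-s)h+b,\qquad\chi+\ddb u>0,
\end{equation}
for a function $u$ and a constant $b$. At $s=0$ it is solved by $(0,0)$.

The linearization in $u$ is an elliptic operator $\mathcal L$ of index zero with no
term of order zero. By the maximum principle, its kernel consists of the constants
and its image contains no nonzero constant. Hence $(v,b)\mapsto\mathcal Lv-b$ is
surjective, and the set of $s$ for which~\eqref{eq:path} is solvable is open.

For closedness, evaluate~\eqref{eq:path} at a maximum point and at a minimum point
of $u$. This gives $|b|\leq\sup_M|h|$. We then apply Sz\'ekelyhidi's a priori
$C^{2,\alpha}$ estimate on compact Hermitian manifolds~\cite[Theorem~2]{Sze}. Besides
monotonicity and concavity, its hypotheses are provided by three facts:
\begin{itemize}
\item $f_\theta\to-\infty$ at the boundary of the positive orthant;
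\item $f_\theta(t\lambda)=f_\theta(\lambda)+(n-\theta)\log t\to+\infty$ as
$t\to+\infty$;
\item the zero function is a $\mathcal C$-subsolution, that is, each level set of
$f_\theta$ meets $\lambda(\chi)+\R_{\geq0}^n$ in a bounded set.
\end{itemize}
The last fact holds because
$f_\theta(\lambda)\geq(1-\theta)\log\max_i\lambda_i+(n-1)\log\min_i\lambda_i$.
The right-hand sides of~\eqref{eq:path} lie in a compact family of smooth functions,
so the estimate for $u-\sup_Mu$ is uniform in $s$. Schauder theory bounds the higher
derivatives. Thus~\eqref{eq:path} is solvable at $s=1$, and we take $c_\theta=e^b$.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $\chi$ be a K\"ahler form with $\int_M\chi^n=1$, and let $G=\eta^{n-1}$ be a
Gauduchon form representing $\{\chi\}^{n-1}$. Then the solutions of~\eqref{eq:aux}
satisfy
\begin{equation}\label{eq:L1}
\lim_{\theta\to1}\int_M\bigl|\chi_\theta^n-\chi_\theta\wedge G\bigr|=0 .
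\end{equation}
\end{lemma}

\begin{proof}
The main point is to show that
\begin{equation}\label{eq:limsup}
\limsup_{\theta\to1}c_\theta\leq1 .
\end{equation}
Suppose this fails. Then there are $c>1$ and $\theta_j\to1$ with
$c_{\theta_j}\geq c^2$. After passing to a subsequence, $u_{\theta_j}$ converges in
$L^1(M)$ to a $\chi$-plurisubharmonic function $u$. Put $T=\chi+\ddb u$. We claim that
\begin{equation}\label{eq:weak}
\langle T^n\rangle\geq c\,\langle T\rangle\wedge G\geq c\,\eta^n
\end{equation}
as measures on $M$.

The claim is local. Define $\varepsilon>0$ by $2(n+1)\varepsilon=\log c$. Around a
given point, choose a coordinate ball $B$ and a Hermitian metric $\eta_0$ with
constant coefficients such that
$e^{-\varepsilon}\eta_0\leq\eta\leq e^{\varepsilon}\eta_0$ on $B$. For every positive
form $\Omega$ and every $\theta$,
\begin{equation}\label{eq:freeze}
|F_\theta(\Omega,\eta)-F_\theta(\Omega,\eta_0)|\leq(n+1)\varepsilon=\tfrac12\log c
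\qquad\text{on }B.
\end{equation}
On $B$ write $\chi_{\theta_j}=\ddb\varphi_j$ and $T=\ddb\varphi$, with
$\varphi_j\to\varphi$ in $L^1$. Let $\rho_r$ be a standard radial mollifier, and on a
smaller ball set $\Omega_{j,r}=\ddb(\varphi_j*\rho_r)$. We apply~\eqref{eq:freeze},
then Jensen's inequality for the concave function $F_{\theta_j}(\cdot,\eta_0)$, and
then~\eqref{eq:freeze} again. The result is
$F_{\theta_j}(\Omega_{j,r},\eta)\geq\log c$. Let $S=\Omega_{j,r}\wedge G/\eta^n$.
Together with the arithmetic--geometric mean inequality, we get
\[
S^n\geq\frac{\Omega_{j,r}^n}{\eta^n}\geq c\,S^{\theta_j},
\qquad\text{and hence}\qquad S\geq1 .
\]
For fixed $r$, the functions $\varphi_j*\rho_r$ converge smoothly to
$\psi_r:=\varphi*\rho_r$. Therefore
\begin{equation}\label{eq:smoothsub}
(\ddb\psi_r)^n\geq c\,\ddb\psi_r\wedge G\geq c\,\eta^n .
\end{equation}

To let $r\to0$, we use the cut-off functions
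\[
g_k(s)=\max(s,-k)-\max(s,1-k)+1\in[0,1],
\]
which vanish for $s\leq-k$. After multiplying~\eqref{eq:smoothsub} by $g_k(\psi_r)$,
we may replace $\ddb\psi_r$ by $\ddb\max(\psi_r,-k)$. As $r$ decreases to $0$, the
bounded plurisubharmonic functions $\max(\psi_r,-k)$ and $\max(\psi_r,1-k)$ decrease
to $\max(\varphi,-k)$ and $\max(\varphi,1-k)$. The Bedford--Taylor convergence
theorem~\cite{BT} and the definition of the non-pluripolar product give
\[
g_k(\varphi)\langle T^n\rangle\geq c\,g_k(\varphi)\langle T\rangle\wedge G
\geq c\,g_k(\varphi)\,\eta^n .
\]
As $k\to\infty$, the functions $g_k(\varphi)$ increase to $1$ outside
$\{\varphi=-\infty\}$. None of the three measures charges that set,
so~\eqref{eq:weak} follows.

The current $\langle T\rangle$ is closed, and $G$ represents $\{\chi\}^{n-1}$. By
Theorem~\ref{thm:mass} and~\eqref{eq:weak},
\[
\int_M\langle T\rangle\wedge G=\int_M\langle T\rangle\wedge\chi^{n-1}
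\geq\int_M\langle T^n\rangle\geq c\int_M\langle T\rangle\wedge G>0 .
\]
This is impossible for $c>1$, which proves~\eqref{eq:limsup}.

Finally, $x^\theta\leq x+1-\theta$ for $x\geq0$. Hence~\eqref{eq:aux} implies
\[
\chi_\theta^n-\chi_\theta\wedge G
\leq(c_\theta-1)_+\,\chi_\theta\wedge G+c_\theta(1-\theta)\,\eta^n .
\]
Both $\chi_\theta^n$ and $\chi_\theta\wedge G$ have mass one. So the integral
in~\eqref{eq:L1} is twice the integral of the positive part, and it is at most
$2(c_\theta-1)_++2c_\theta(1-\theta)\int_M\eta^n$. This tends to zero
by~\eqref{eq:limsup}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
It suffices to treat $(1-2\varepsilon)\Gamma+\varepsilon\alpha^{n-1}$ for small
$\varepsilon>0$. So we may assume that $\Gamma$ and $\alpha^{n-1}-\Gamma$ are interior
points of $\E^*$. By Proposition~\ref{prop:Lamari}, they are represented by Gauduchon
forms $G_1$ and $G_2$. The Gauduchon form $G=G_1+G_2$ then represents $\alpha^{n-1}$.

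Let $\chi_\theta\in\alpha$ be the K\"ahler forms that Lemma~\ref{lem:approx}
associates with $G$. By Yau's theorem~\cite{Yau}, there are K\"ahler forms
$\chi'_\theta\in\beta$ with $(\chi'_\theta)^n=\chi_\theta^n$. Let
$\lambda_1\geq\dots\geq\lambda_n>0$ be the eigenvalues of $\chi'_\theta$ with respect
to $\chi_\theta$. Their product is one, so $\lambda_n\leq1$. The function
$x-1-\log x$ is nonnegative, and it is at least $\frac12(1-x)^2$ on $(0,1]$. Thus
\[
\tfrac12(1-\lambda_n)^2\leq\sum_i(\lambda_i-1-\log\lambda_i)
=n\,\frac{\chi'_\theta\wedge\chi_\theta^{n-1}}{\chi_\theta^n}-n .
\]
Integration gives
\begin{equation}\label{eq:L2}
\int_M(1-\lambda_n)^2\,\chi_\theta^n\leq2n\,\delta(\alpha,\beta).
\end{equation}
We have $\chi_\theta-\chi'_\theta\leq(1-\lambda_n)\chi_\theta$, with
$0\leq1-\lambda_n\leq1$, and $0<G_1\leq G$. Therefore
\begin{align*}
\Gamma\cdot(\alpha-\beta)&=\int_M(\chi_\theta-\chi'_\theta)\wedge G_1
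\leq\int_M(1-\lambda_n)\,\chi_\theta\wedge G\\
&\leq\int_M(1-\lambda_n)\,\chi_\theta^n
+\int_M\bigl|\chi_\theta^n-\chi_\theta\wedge G\bigr| .
\end{align*}
By~\eqref{eq:L2} and the Cauchy--Schwarz inequality, the first term is at most
$\sqrt{2n\,\delta(\alpha,\beta)}$. The second term tends to zero as $\theta\to1$.
\end{proof}

\section{Sharp stability for big classes}\label{sec:stability}

We apply Proposition~\ref{prop:key} to a Lagrange multiplier of the maximization
problem that defines $m(\alpha,\beta)$. Condition~\eqref{eq:sandwich} will be checked
separately on modified nef classes and on prime divisors.

\subsection{Monotonicity of the derivative of the volume}

\begin{lemma}\label{lem:monotone}
Let $\gamma$ be big, and let $\xi=Z+\{N\}$ with $Z$ modified nef and $N$ an effective
$\R$-divisor. Suppose that $\zeta$ is either a modified nef class or the class of a
prime divisor that is not a component of $N$. Then
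\[
\langle\gamma^{n-1}\rangle\cdot\zeta\leq\langle(\gamma+\xi)^{n-1}\rangle\cdot\zeta .
\]
\end{lemma}

\begin{proof}
In the first case we may assume by continuity that $\zeta=\mu_*\widetilde\zeta$, with
$\widetilde\zeta$ K\"ahler. Let $E$ be an exceptional prime divisor of $\mu$.
By~\ref{V1} and~\ref{V2}, $\vol(\mu^*\gamma+s\{E\})=\vol(\gamma)$ for $s\geq0$. So the
differential of the volume at $\mu^*\gamma$ vanishes on $\{E\}$, and hence on
$\mu^*\zeta-\widetilde\zeta$. Since
$\vol(\gamma+s\zeta)=\vol(\mu^*\gamma+s\mu^*\zeta)$,
Theorem~\ref{thm:derivative}(i) gives
\[
\langle\gamma^{n-1}\rangle\cdot\zeta
=\langle(\mu^*\gamma)^{n-1}\rangle\cdot\widetilde\zeta .
\]
The right-hand side is increasing in $\gamma$ by~\ref{V3}.

Now let $\zeta=\{D\}$, and fix $\varepsilon>0$. The class $Z+\varepsilon\{\omega\}$ is
modified K\"ahler, so it contains a closed positive current that is smooth outside
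an analytic set of codimension at least two. Adding $[N]$, we obtain a closed
positive current $R\in\xi+\varepsilon\{\omega\}$ that is smooth near a general point
of $D$. The current $T_{\gamma+\xi+2\varepsilon\omega}$ is less singular than
$T_{\gamma+\varepsilon\omega}+R$. If the potentials of $T_{\gamma+\varepsilon\omega}$
are not identically $-\infty$ on $D$, all these currents can be pulled back to a
K\"ahler desingularization of $D$. There, multilinearity and Theorem~\ref{thm:mass}
give
\[
\int_{D_{\mathrm{reg}}}\langle T_{\gamma+\varepsilon\omega}^{n-1}\rangle
\leq\int_{D_{\mathrm{reg}}}\langle(T_{\gamma+\varepsilon\omega}+R)^{n-1}\rangle
\leq\int_{D_{\mathrm{reg}}}\langle T_{\gamma+\xi+2\varepsilon\omega}^{n-1}\rangle ,
\]
where the currents are restricted to $D_{\mathrm{reg}}$. Otherwise the first integral
is zero, and it is again at most the last one. Letting $\varepsilon\to0$ and using
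both parts of Theorem~\ref{thm:derivative}, we obtain the lemma.
\end{proof}

\subsection{The case of K\"ahler classes}

\begin{proposition}\label{prop:dichotomy}
Let $\alpha$ and $\beta$ be K\"ahler classes with $\alpha^n=\beta^n=1$. Put
$\delta=\delta(\alpha,\beta)$ and $v=m(\alpha,\beta)\in(0,1]$. Then
\begin{equation}\label{eq:dichotomy}
v\log\frac1v\leq n\bigl(\delta+\sqrt{2n\delta}\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Let $\gamma$ maximize the volume on the convex set $(\alpha-\E)\cap(\beta-\E)$. Then
$\gamma$ is big. By Theorem~\ref{thm:derivative}(i), $\langle\gamma^{n-1}\rangle$ lies
in the outer normal cone of this set at $\gamma$. The origin is an interior point of
both $\alpha-\E$ and $\beta-\E$, so this normal cone is the sum of the normal cones of
the two sets~\cite[Corollary~23.8.1]{Roc}. In other words,
\begin{equation}\label{eq:multipliers}
\langle\gamma^{n-1}\rangle=\Gamma_1+\Gamma_2,\qquad\Gamma_1,\Gamma_2\in\E^*,\qquad
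\Gamma_1\cdot(\alpha-\gamma)=\Gamma_2\cdot(\beta-\gamma)=0 .
\end{equation}

We claim that $\alpha^{n-1}-\Gamma_1\in\E^*$. Write $\alpha-\gamma=Z+\{N\}$ as in
Proposition~\ref{prop:Zariski}. If $D$ is a component of $N$, then
$\Gamma_1\cdot\{D\}=0$, because $\Gamma_1$ lies in $\E^*$ and vanishes on
$\alpha-\gamma$. If $\zeta$ is modified nef or is the class of any other prime
divisor, then Lemma~\ref{lem:monotone} gives
\[
\Gamma_1\cdot\zeta\leq\langle\gamma^{n-1}\rangle\cdot\zeta\leq\alpha^{n-1}\cdot\zeta .
\]
Modified nef classes and prime divisors generate $\E$, so the claim holds.

Hence $\Gamma=\alpha^{n-1}-\Gamma_1$ satisfies~\eqref{eq:sandwich}. Since
$\alpha^{n-1}\cdot(\beta-\alpha)=\delta$, Proposition~\ref{prop:key} yields
\[
\Gamma_1\cdot(\beta-\alpha)=\delta+\Gamma\cdot(\alpha-\beta)
\leq\delta+\sqrt{2n\delta}.
\]
On the other hand, by~\eqref{eq:multipliers} and~\eqref{eq:Euler},
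\[
\Gamma_1\cdot(\beta-\alpha)=\Gamma_1\cdot(\beta-\gamma)
=\langle\gamma^{n-1}\rangle\cdot(\beta-\gamma)
\geq v\bigl(v^{-1/n}-1\bigr)\geq\frac vn\log\frac1v .
\]
The two bounds together give~\eqref{eq:dichotomy}.
\end{proof}

For small $\delta$, inequality~\eqref{eq:dichotomy} says that $v$ is close to $1$ or
close to $0$. A continuity argument excludes the second possibility.

\begin{proposition}\label{prop:Kahler}
Inequality~\eqref{eq:main} holds when $\alpha$ and $\beta$ are K\"ahler.
\end{proposition}

\begin{proof}
Normalize $\alpha^n=\beta^n=1$, and put $\delta=\delta(\alpha,\beta)$ and
$\kappa=n(\delta+\sqrt{2n\delta})$. For $0\leq t\leq1$, let $\beta_t$ be the multiple
of $(1-t)\alpha+t\beta$ that has volume one. Since $\vol((1-t)\alpha+t\beta)\geq1$, we
have $\delta(\alpha,\beta_t)\leq t\delta\leq\delta$. So $v_t:=m(\alpha,\beta_t)$
satisfies $v_t\log(1/v_t)\leq\kappa$.

The function $v_t$ is continuous. Indeed, given $\varepsilon>0$, we have
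$(1-\varepsilon)\beta_t\leq\beta_{t'}$ whenever $|t-t'|$ is small enough, and then
$v_{t'}\geq(1-\varepsilon)^nv_t$.

If $\kappa<1/e$, then $v_t$ never equals $1/e$. As $v_0=1$, we get $v_1>1/e$, and
\[
1-v_1\leq\log(1/v_1)\leq e\kappa .
\]
If $\kappa\geq1/e$, the bound $1-v_1\leq e\kappa$ is trivial. Thus
$A(\alpha,\beta)\leq2e\kappa$ in both cases.

When $\delta\geq1/(16n^3)$, inequality~\eqref{eq:main} follows from $A\leq2$.
Otherwise $\delta\leq\sqrt{n\delta}/(4n^2)\leq\sqrt{n\delta}/16$, and
\[
A(\alpha,\beta)\leq2e\bigl(\sqrt2+\tfrac1{16}\bigr)n^{3/2}\sqrt\delta
\leq9\,n^{3/2}\sqrt\delta .\qedhere
\]
\end{proof}

\subsection{Passage to big classes}

The constant in Proposition~\ref{prop:Kahler} depends only on $n$, so we may use it on
any modification of $M$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $\vol(\alpha)=\vol(\beta)=1$, and fix $0<\tau<1$. By~\ref{V4}, after
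scaling down, there are a modification $\mu$ and K\"ahler classes
$\widetilde\alpha\leq\mu^*\alpha$ and $\widetilde\beta\leq\mu^*\beta$, both of volume
$\tau$. By~\ref{V3},
\[
1+\delta(\widetilde\alpha,\widetilde\beta)
=\tau^{-1}\,\widetilde\alpha^{\,n-1}\cdot\widetilde\beta
\leq\tau^{-1}\bigl(1+\delta(\alpha,\beta)\bigr).
\]
If $\widetilde\gamma\leq\widetilde\alpha$ and $\widetilde\gamma\leq\widetilde\beta$,
then $\mu_*\widetilde\gamma\leq\alpha$ and $\mu_*\widetilde\gamma\leq\beta$, and
$\vol(\mu_*\widetilde\gamma)\geq\vol(\widetilde\gamma)$ by~\ref{V2}. Hence
Proposition~\ref{prop:Kahler} gives
\[
m(\alpha,\beta)\geq m(\widetilde\alpha,\widetilde\beta)
\geq\tau\Bigl(1-\tfrac92\,n^{3/2}
\sqrt{\tau^{-1}\bigl(1+\delta(\alpha,\beta)\bigr)-1}\Bigr).
\]
Letting $\tau\to1$ gives~\eqref{eq:main}.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $\alpha$ be a K\"ahler class of volume one. If $h^{1,1}(M)\geq2$, choose $\xi\neq0$
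with $\alpha^{n-1}\cdot\xi=0$, and let $\beta_s$ be the multiple of $\alpha+s\xi$ that
has volume one. Then $\delta(\alpha,\beta_s)=O(s^2)$. If $\gamma$ realizes
$v=m(\alpha,\beta_s)$, then~\eqref{eq:Euler} shows that
$\alpha^{n-1}\cdot(\alpha-\gamma)$ and $\beta_s^{n-1}\cdot(\beta_s-\gamma)$ are at most
$1-v^{1/n}\leq A(\alpha,\beta_s)$. The classes $\alpha-\gamma$ and $\beta_s-\gamma$ are
pseudoeffective, so their norms are $O(A(\alpha,\beta_s))$. It follows that
$A(\alpha,\beta_s)\geq c|s|$ for small $s$, with $c>0$. Thus the exponent $2$
in~\eqref{eq:main} cannot be lowered, even with a constant depending on $M$.

For the dependence on $n$ we use boxes, as in~\cite{Har}. On $(\mathbb P^1)^n$, let
$\alpha=(1,\dots,1)$ and $k=\lfloor n/2\rfloor$. Let $\beta$ have $k$ entries $e^s$,
$k$ entries $e^{-s}$, and one entry $1$ if $n$ is odd. For $s>0$ we find
$A=2(1-e^{-ks})$ and $\delta=\frac{2k}{n}(\cosh s-1)$, so $A^2/\delta\to4kn$ as $s\to0$.
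The best constant in~\eqref{eq:main} therefore lies between $2n(n-1)$ and $81n^3$.
\end{remark}

\subsection{The triangle inequality and the Brunn--Minkowski inequality}

The next lemma replaces the inclusion--exclusion formula for sets. It is an analogue
for classes of the diamond inequality of Darvas--Di Nezza--Lu~\cite{DDL2} for
singularity types.

\begin{lemma}\label{lem:triangle}
Let $\gamma_1,\gamma_2,\sigma$ be big classes with $\gamma_1\leq\sigma$ and
$\gamma_2\leq\sigma$. Then
\begin{equation}\label{eq:diamond}
m(\gamma_1,\gamma_2)\geq\vol(\gamma_1)+\vol(\gamma_2)-\vol(\sigma).
\end{equation}
Consequently, $A(\alpha,\beta)\leq A(\sigma,\alpha)+A(\sigma,\beta)$ for all big classes
$\alpha,\beta,\sigma$.
\end{lemma}

\begin{proof}
Write $\xi_i:=\sigma-\gamma_i=Z_i+\{N_i\}$ as in Proposition~\ref{prop:Zariski}.
Subtracting the coefficientwise minimum of $N_1$ and $N_2$ from $\sigma$ preserves the
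hypotheses and does not increase $\vol(\sigma)$. So we may assume that $N_1$ and $N_2$
have no common component. We may also assume that the right-hand side $w$
of~\eqref{eq:diamond} is positive.

For $0\leq s\leq1$, as long as $\gamma_2-s\xi_1$ is big, Lemma~\ref{lem:monotone} gives
\[
\langle(\gamma_2-s\xi_1)^{n-1}\rangle\cdot\xi_1
\leq\langle(\sigma-s\xi_1)^{n-1}\rangle\cdot\xi_1 .
\]
By Theorem~\ref{thm:derivative}(i), the function
$\vol(\gamma_2-s\xi_1)-\vol(\sigma-s\xi_1)$ is nondecreasing in that range. Since
$\gamma_1\leq\sigma-s\xi_1$, we obtain
\[
\vol(\gamma_2-s\xi_1)\geq\vol(\sigma-s\xi_1)+\vol(\gamma_2)-\vol(\sigma)\geq w>0 .
\]
By continuity of the volume, $\gamma_2-s\xi_1$ stays big up to $s=1$. The class
$\gamma_2-\xi_1=\gamma_1-\xi_2$ lies below both $\gamma_1$ and $\gamma_2$, and its
volume is at least $w$. This proves~\eqref{eq:diamond}.

For the last assertion, let $\gamma_1$ realize $m(\widehat\sigma,\widehat\alpha)$ and
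let $\gamma_2$ realize $m(\widehat\sigma,\widehat\beta)$. Then
\[
m(\widehat\alpha,\widehat\beta)\geq m(\gamma_1,\gamma_2)
\geq m(\widehat\sigma,\widehat\alpha)+m(\widehat\sigma,\widehat\beta)-1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BM}]
Let $\sigma=\alpha+\beta=a\widehat\alpha+b\widehat\beta$. By~\ref{V3} and
Theorem~\ref{thm:main},
\begin{align*}
\vol(\sigma)^{1/n}=\langle\widehat\sigma^{\,n-1}\cdot\sigma\rangle
&\geq a\bigl(1+\delta(\sigma,\alpha)\bigr)+b\bigl(1+\delta(\sigma,\beta)\bigr)\\
&\geq a+b+\frac{aA(\sigma,\alpha)^2+bA(\sigma,\beta)^2}{81\,n^3}.
\end{align*}
We conclude by the inequality $ax^2+by^2\geq\frac{ab}{a+b}(x+y)^2$ and
Lemma~\ref{lem:triangle}.
\end{proof}

\subsection{Convex bodies}

We finish by returning to $\R^n$. Only projective manifolds are needed for this step.

\begin{proof}[Proof of Corollary~\ref{cor:convex}]
All the quantities involved are continuous for the Hausdorff distance, so we may
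assume that $K$ and $L$ are rational polytopes. Let $M$ be a smooth projective toric
variety whose fan refines their normal fans. Let $u_i$ be the primitive generators of
its rays and $D_i$ the corresponding invariant divisors. For a real vector $h=(h_i)$,
put
\[
[h]=\sum_ih_i\{D_i\},\qquad
P_h=\{x\in\R^n:\ x\cdot u_i\geq-h_i\text{ for all }i\}.
\]
We use the following standard facts; see~\cite{CLS}. Every class in $H^{1,1}(M,\R)$ has
the form $[h]$, and $[h]=0$ exactly when $h_i=x\cdot u_i$ for some $x$. The cone $\E$ is
generated by the classes $\{D_i\}$, and $\vol([h])=n!\,|P_h|$. The vector
$h^K_i=-\min_{x\in K}x\cdot u_i$ defines a nef and big class $\alpha=[h^K]$ with
$P_{h^K}=K$. In the same way $L$ defines $\beta=[h^L]$, and
\[
\alpha^{n-1}\cdot\beta=n!\,V(K,\dots,K,L),\qquad\vol(\alpha+\beta)=n!\,|K+L| .
\]
In particular, $\delta(\alpha,\beta)=\delta(K,L)$.

If $[h]\leq\alpha$, then $h_i-x\cdot u_i\leq h_i^K$ for some $x$ and all $i$, so
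$x+P_h\subset K$. Likewise, if $[h]\leq r\beta$, then a translate of $P_h$ lies in $rL$.
Conversely, the choice $h_i=\min(h_i^K,\,rh_i^L-x\cdot u_i)$ gives a class below both
$\alpha$ and $r\beta$, with $P_h=K\cap(x+rL)$. Hence
\[
m(\alpha,r\beta)=n!\max_{x\in\R^n}|K\cap(x+rL)| .
\]
For $r=(|K|/|L|)^{1/n}$ this says that $A(\alpha,\beta)=A(K,L)$. The two assertions now
follow from Theorems~\ref{thm:main} and~\ref{thm:BM}.
\end{proof}

\end{document}
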